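\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[de]{Remark}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}

\title{Quasi-isometric rigidity for outer automorphism groups of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=G_1\ast\dots\ast G_k\ast F_N$, with $k\ge 1$ and $k+N\ge 5$, where the $G_i$ are one-ended torsion-free hyperbolic groups of the same cohomological dimension over some field. We prove that every quasi-isometry of $\Out(G)$ is at bounded distance from a left translation. Every finitely generated group quasi-isometric to $\Out(G)$ is then a finite-index subgroup of $\Out(G)$, up to a finite kernel. We prove a similar theorem for factors that are not hyperbolic. The results apply to mapping class groups of connected sums of hyperbolic $3$-manifolds. They do not cover the case where $G$ is free.
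\end{abstract}

\section*{Introduction}

Apart from a few surfaces of low complexity, every quasi-isometry of a mapping class group is at bounded distance from a left translation. This theorem of Behrstock--Kleiner--Minsky--Mosher \cite{BKMM12} and Hamenst\"adt \cite{Ham05} is one of the main achievements of the theory built on the curve graph. Rafi and Schleimer used it, together with the Gromov boundary of the curve graph, to show that this graph is rigid too \cite{RS11}.

Much work has gone into carrying this theory over to outer automorphism groups of free groups and free products. Guirardel and Levitt constructed an outer space for free products \cite{GL07}. Horbez introduced the graphs of free and cyclic splittings of a free product and described the Gromov boundary of the latter \cite{Hor16}, which led to a Tits alternative \cite{Hor14}. Several forms of rigidity are known for $\Out(F_N)$: they concern the symmetries of outer space \cite{BV01}, commensurations \cite{FH07,HW20} and measure equivalence \cite{GH21}. Guerch determined the symmetries of the outer space of a free product of groups of order two \cite{Gue20}. For one-ended hyperbolic groups, the geometry of $\Out(G)$ is closely tied to mapping class groups, see \cite{Lev05,HM26}. When $G$ has many free factors, we know of no published quasi-isometric rigidity theorem for $\Out(G)$.

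\medskip

In this paper we prove such a theorem for free products with one-ended factors.

\begin{theo}\label{intro-hyp}
Let $G=G_1\ast\dots\ast G_k\ast F_N$, with $k\ge 1$ and $k+N\ge 5$. Assume that the $G_i$ are one-ended torsion-free hyperbolic groups, with the same cohomological dimension $m$ over some field $\K$.
\begin{enumerate}
\item Every quasi-isometry of $\Out(G)$ is at bounded distance from the left translation by a unique element of $\Out(G)$.
\item Every finitely generated group quasi-isometric to $\Out(G)$ has a homomorphism to $\Out(G)$ with finite kernel and finite-index image.
\item If $G'$ satisfies the same hypotheses, for the same $\K$ and $m$, and if $\Out(G')$ is quasi-isometric to $\Out(G)$, then $G'$ is isomorphic to $G$.
\end{enumerate}
\end{theo}

The condition on dimensions is empty when $k=1$. So the theorem applies to $H\ast F_N$ for every one-ended torsion-free hyperbolic group $H$ and every $N\ge 4$. It also applies to every torsion-free hyperbolic group of cohomological dimension $2$ with at least five Grushko factors, counting the cyclic ones.

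Another example is $\pi_1(M)$, where $M$ is a connected sum of at least five closed orientable $3$-manifolds, each either hyperbolic or equal to $S^2\times S^1$, and at least one hyperbolic. The map from the mapping class group of $M$ to $\Out(\pi_1(M))$ has finite kernel and finite-index image \cite{McC90,HW10}, so this mapping class group is quasi-isometrically rigid.

The group $G$ itself is very flexible. For instance, all free products of five closed hyperbolic surface groups are quasi-isometric to each other \cite{PW02}. By the third assertion, their outer automorphism groups are quasi-isometric only when the surfaces are the same.

\medskip

Hyperbolicity plays no role in the proof, and we now give the general statement. Fix a field $\K$ and an integer $m$. Let $\mathcal{G}_m$ be the class of free products
$$G=G_1\ast\dots\ast G_k\ast F_N,\qquad k\ge 1,\quad k+N\ge 5,$$
in which every $G_i$ is one-ended, has a finite classifying space (is \emph{of type $F$}), has cohomological dimension $m$ over $\K$, and has no finite conjugacy class other than $\{1\}$. Let $\Out^t(G)$ be the normal subgroup of $\Out(G)$ made of the automorphisms that agree on each $G_i$ with a conjugation by an element of $G$. A group $\Gamma$ with $\Out^t(G)\subseteq\Gamma\subseteq\Out(G)$ is \emph{admissible} if $\Gamma/\Out^t(G)$ is virtually a duality group of type $F$. We count the trivial group as a duality group, so $\Out^t(G)$ is always admissible. Admissible groups are finitely generated. An \emph{outer isomorphism} is an isomorphism up to conjugation.

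\begin{theo}\label{intro-main}
Let $G,G'\in\mathcal{G}_m$, let $\Gamma\subseteq\Out(G)$ and $\Gamma'\subseteq\Out(G')$ be admissible, and let $f:\Gamma\to\Gamma'$ be a quasi-isometry. Then there is a unique outer isomorphism $\theta:G\to G'$ such that
$$\{f(\gamma)^{-1}\theta\gamma\mid\gamma\in\Gamma\}$$
is finite. This set is contained in a finite set that only depends on $\Gamma$, $\Gamma'$ and the quasi-isometry constants of $f$.
\end{theo}

\begin{cor}\label{intro-cor}
Let $G\in\mathcal{G}_m$, and let $\Gamma\subseteq\Out(G)$ be admissible. Every finitely generated group quasi-isometric to $\Gamma$ has a homomorphism to $\Out(G)$ with finite kernel, whose image is commensurable to $\Gamma$.
\end{cor}

In particular, every quasi-isometry of $\Gamma$ induces automorphisms of the graphs of splittings studied in \cite{Hor16}, and homeomorphisms of their boundaries. Some lower bound on $k+N$ is needed, since $\Out^t(G_1\ast G_2)=G_1\times G_2$, but we do not claim that $5$ is optimal. Our method does not settle the quasi-isometric rigidity of $\Out(F_N)$, nor the case of one-ended factors of different dimensions. Remark \ref{limits} explains why.

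\medskip

Here is an outline of the proof. Call a tree in outer space \emph{reduced} if all its vertices have nontrivial stabilizer. The first step shows that $f$ coarsely permutes the stabilizers of the reduced trees. These stabilizers all have the same dimension $\nu$, and the other simplices of the spine of outer space only contribute to the cohomology of $\Gamma$ in degrees at most $\nu-m+1$. Above this degree, the cochain complex of $\Gamma$ splits as a sum indexed by the reduced trees. One-endedness of the factors is what we need to prove that $f$ cannot break a summand into pieces. Using top-dimensional homology to locate subspaces is an idea of Whyte, see \cite{Mos07,MSW03}. We work with the coarse algebraic topology of \cite{Ger93,KK05}. Our stabilizers need not satisfy any form of duality, and outer space is not a tree.

The second step reads the sliding moves between reduced trees from the coarse intersections of their stabilizers. The third step shows that a bijection respecting these moves comes from an isomorphism of free products. Its general plan follows Bridson--Vogtmann \cite{BV01}, and we recover the multiplication in the factors in the way a group is recovered from its Dowling geometry \cite{Dow73}.

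\paragraph*{Structure of the paper.}
Section \ref{sec-background} contains background on outer space and on coarse homological algebra. We compute intersections of stabilizers of reduced trees in Section \ref{sec-turns}, and we prove in Section \ref{sec-homology} that quasi-isometries permute these stabilizers. Section \ref{sec-comb} is devoted to the combinatorial rigidity statement. The theorems above are proved in Section \ref{sec-end}.

\section{Background}\label{sec-background}

Throughout the paper $G\in\mathcal{G}_m$, and we let $r:=N+k-1\ge 4$. The group $G$ is torsion-free and the $G_i$ have trivial center. One-endedness gives $H^j(G_i;\K G_i)=0$ for $j\le 1$, while $H^m(G_i;\K G_i)\neq 0$. Hence $m\ge 2$.

\subsection{Free products and outer space}

Let $\cV$ be the set of all conjugates of the $G_i$, and let $\cF:=\{[G_1],\dots,[G_k]\}$. Every automorphism of $G$ permutes $\cV$. The finite-index subgroup $\Out(G,\cF)$ preserving each class $[G_i]$ maps onto $\prod_i\Out(G_i)$, with kernel $\Out^t(G)$.

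A \emph{Grushko tree} is a minimal simplicial $G$-tree with trivial edge stabilizers, whose nontrivial vertex stabilizers are the elements of $\cV$. Vertices with nontrivial stabilizer are \emph{special}, and the other vertices are required to have valence at least $3$. The \emph{spine} of outer space is the geometric realization of the poset of Grushko trees, ordered by collapse. It is contractible, and $\Out^t(G)$ acts on it with finitely many orbits of simplices \cite{GL07}.

A \emph{direction} at a vertex $x$ of $T$ is an oriented edge with origin $x$. An \emph{arc} is a $G$-orbit of edges, and an \emph{end} is a $G$-orbit of directions. Thus arcs and ends are the edges and half-edges of $T/G$. Let $s(T)$ be the number of ends based at special vertices, and let $n(T)$ be the number of orbits of nonspecial vertices. An Euler characteristic count gives
\begin{equation}\label{euler}
s(T)+n(T)\le 2r.
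\end{equation}
The tree $T$ is \emph{reduced} if $n(T)=0$. In this case it has $r$ arcs, and $s(T)=2r$. Identifying each vertex with its stabilizer, we view a reduced tree as a $G$-invariant tree with vertex set $\cV$. The set of reduced trees is denoted by $\cR$, or by $\cR(G)$.

\subsection{Stabilizers}\label{sec-stab}

Let $\Gamma$ be admissible. Choose a duality group $Q$ of type $F$ that has finite index in the image of $\Gamma\cap\Out(G,\cF)$ in $\prod_i\Out(G_i)$, and let $q$ be its dimension. View $F_N$ as the quotient of $G$ by the normal closure of the $G_i$. Let $\Gamma^0$ be the finite-index subgroup of $\Gamma\cap\Out(G,\cF)$ made of the elements that map into $Q$ and act trivially on $H_1(F_N;\mathbb{Z}/3\mathbb{Z})$. We write $\Gamma_T$ for the stabilizer in $\Gamma^0$ of a Grushko tree $T$.

An automorphism of the graph $T/G$ that fixes the special vertices and acts trivially on homology modulo $3$ is the identity. So $\Gamma_T$ fixes every end of $T$, and every collapse of $T$. As the $G_i$ have trivial center, the description of stabilizers in \cite{Lev05} and \cite[Section 5]{GL07} gives an exact sequence
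\begin{equation}\label{stab}
1\to\prod_h G_h\to\Gamma_T\to Q\to 1.
\end{equation}
Here $h$ ranges over the $s(T)$ ends based at special vertices, and $G_h$ is the stabilizer of the origin of a direction $d_h$ representing $h$. We always choose these \emph{reference directions} so that ends based at the same vertex of $T/G$ have representatives with the same origin. The kernel in \eqref{stab} is the group of \emph{twists}. Up to the action of an element of $G$, the twist $(u_h)_h$ acts on the directions at such an origin by $gd_h\mapsto gu_hd_h$.

\subsection{Coarse geometry notions}\label{sec-coarse}

Given two subgroups $A,B$ of a finitely generated group, we write $A\preceq B$ if $A\cap B$ has finite index in $A$. This holds if and only if $A$ lies in a bounded neighborhood of $B$. Moreover, the intersection of bounded neighborhoods of $A$ and $B$ lies in a bounded neighborhood of $A\cap B$. See \cite[Section 2]{MSW11}.

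Let $L$ be a group with a finite resolution $F$ of $\K$ by finitely generated free $\K L$-modules. Fix a basis of $F$ over $\K L$. The translates $\gamma b$ of the basis elements are called \emph{cells}, and $\gamma b$ is \emph{located} at $\gamma\in L$. Let $C^\ast(L)$ be the complex of finitely supported cochains on $F$, with differential $\delta$. Its cohomology is $H^\ast(L;\K L)$.

A linear map between spaces of chains or cochains is \emph{controlled} if it sends each cell to a combination of cells at uniformly bounded distance from it. It is \emph{controlled over} a quasi-isometry $f$ if it sends each cell located at $\gamma$ to a combination of cells at uniformly bounded distance from $f(\gamma)$. Transposes of such maps preserve finite supports. The next two facts are proved by induction on the degree, see \cite{Ger93,KK05}.

\begin{itemize}
\item[(C1)] A quasi-isometry $f:L\to L'$ induces an augmentation-preserving chain map $F\to F'$ which is controlled over $f$, with a bound that only depends on the constants of $f$. We denote its transpose by $f^\#$.
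\item[(C2)] A controlled chain map $F\to F$ that acts by $\lambda$ on $H_0(F)=\K$ is homotopic to $\lambda\,\mathrm{id}$ through a controlled homotopy.
\end{itemize}

We also use a construction of Wall \cite{Wal61}. Given an exact sequence of modules $\dots\to M_1\to M_0\to\K\to 0$ and a free resolution $F^p$ of each $M_p$, there is a free resolution of $\K$ whose underlying graded module is the sum of the $F^p$ shifted by $p$, and which contains $F^0$ as a subcomplex. In particular, lengths of finite free resolutions add up in group extensions. A group of type $F$ has a finite free resolution over $\K$ whose length is its cohomological dimension over $\K$ \cite[Chapter VIII]{Bro82}. By \eqref{stab}, the group $\Gamma_T$ has one of length $ms(T)+q$.

\section{Intersections of stabilizers of reduced trees}\label{sec-turns}

\subsection{Turns and slides}

Let $T\in\cR$. An \emph{oriented turn} $(d,d')$ is the $G$-orbit of a pair of distinct directions with the same origin. A \emph{turn} is an oriented turn up to exchanging $d$ and $d'$. It is \emph{proper} if $d$ and $d'$ belong to distinct arcs.

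If $d=[x,y]$ and $d'=[x,z]$ form a proper turn, then replacing the orbit of $[x,y]$ by the orbit of $[z,y]$ yields a reduced tree $T[d,d']$. We say that it is obtained by \emph{sliding} $d$ along $d'$, and that it is a \emph{neighbor} of $T$. Neighbors of $T$ are in bijection with its oriented proper turns. The set $\{T,T[d,d'],T[d',d]\}$ is called a \emph{line}. Its elements correspond to the three ways of keeping two sides of the triangle $xyz$. Lines through $T$ are in bijection with its proper turns.

Given a set $\Sigma$ of turns of $T$, let $\Gamma_T(\Sigma)$ be the subgroup of $\Gamma_T$ that fixes each of them with its orientations. If $T'\in\cR$, every edge of $T'$ determines a geodesic path in $T$ with the same endpoints. Let $\Sigma(T,T')$ be the finite set of turns crossed by these paths.

\begin{lemma}\label{intersections}
For all $T,T'\in\cR$, we have $\Gamma_T\cap\Gamma_{T'}=\Gamma_T(\Sigma(T,T'))$. If $T'\neq T$, then $\Sigma(T,T')$ contains a proper turn.
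\end{lemma}

\begin{proof}
An element of $\Gamma_T\cap\Gamma_{T'}$ preserves every end of $T'$. So it preserves the orbit of the corresponding oriented path in $T$, and the oriented turns along this path. Conversely, edge stabilizers are trivial, so an oriented path is determined up to translation by its first end and its sequence of oriented turns. Hence every element of $\Gamma_T(\Sigma(T,T'))$ preserves the set of edges of $T'$.

Assume that $\Sigma(T,T')$ contains no proper turn. Then every arc of $T'$ runs inside a single arc of $T$. Every arc of $T$ is crossed because $T'$ is connected, and both trees have $r$ arcs. So distinct arcs of $T'$ run inside distinct arcs of $T$.

Consider two distinct directions of $T'$ with the same origin. Their paths in $T$ can only overlap if they represent the two ends of a loop of $T'/G$. In this case, the element of $G$ sending one direction to the reverse of the other is hyperbolic in $T'$, hence also in $T$. So the two paths do not have the same midpoint, and they overlap along less than half of their length. It follows that the endpoints of any geodesic of $T'$ with at least two edges are at distance greater than $1$ in $T$. Every edge of $T$ is therefore an edge of $T'$, and $T=T'$.
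\end{proof}

In particular, we have $\Gamma_T(\Sigma)\preceq\Gamma_{T'}$ if and only if every turn in $\Sigma(T,T')$ has a finite orbit under $\Gamma_T(\Sigma)$.

\begin{lemma}\label{closure}
Let $\Sigma$ be a set of at most two proper turns of $T$, which do not join the same pair of ends. Choose reference directions so that every turn in $\Sigma$ has the form $(d_h,d_{h'})$. Let $\sim$ be the equivalence relation on ends generated by the pairs joined by $\Sigma$. Then the turns with finite orbit under $\Gamma_T(\Sigma)$ are the turns $(d_h,d_{h'})$ with $h\sim h'$ and $h\neq h'$, and these are fixed.
\end{lemma}

\begin{proof}
Given an equivalence class of ends, any element of $\Gamma_T(\Sigma)$ has a representative that fixes one reference direction in this class. This representative then fixes all of them. So the listed turns are fixed.

Conversely, $\Gamma_T(\Sigma)$ contains all twists $(u_h)_h$ such that $u_h$ only depends on the class of $h$. Such a twist sends $(d_h,gd_{h'})$ to $(d_h,u_h^{-1}gu_{h'}d_{h'})$. The orbit is infinite if $h\not\sim h'$, because $G_h$ is infinite. It is also infinite if $h\sim h'$ and $g\neq 1$, because the conjugacy class of $g$ in $G_h$ is infinite.
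\end{proof}

\begin{cor}\label{lines}
Let $T,T'\in\cR$.
\begin{enumerate}
\item We have $\Gamma_T\preceq\Gamma_{T'}$ only if $T'=T$.
\item If $\tau$ is a proper turn of $T$, then $\Gamma_T(\tau)\preceq\Gamma_{T'}$ if and only if $T'$ lies on the line of $\tau$.
\item The neighbors of $T$ are the trees $T'\neq T$ for which $\Gamma_T\cap\Gamma_{T'}$ is maximal for $\preceq$ among such intersections.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{closure} with $\Sigma=\emptyset$, and then with $\Sigma=\{\tau\}$. In the second case, notice that a path that crosses no turn other than $\tau$ has length at most $2$. This gives the first two assertions. By Lemma \ref{intersections}, if $T'\neq T$ then $\Gamma_T\cap\Gamma_{T'}\subseteq\Gamma_T(\tau)$ for some proper turn $\tau$, with equality when $T'$ is a neighbor. The third assertion follows.
\end{proof}

\subsection{Blocks}

Let $\sigma\neq\tau$ be proper turns of $T$. They involve two, three or four arcs. In the last two cases, we associate to them a set $\cB(\sigma,\tau)\subseteq\cR$, which we call a \emph{block}.

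If they involve four arcs, the slides at $\sigma$ and at $\tau$ can be performed independently. The block consists of the $9$ resulting trees. Each of these trees lies on exactly two lines contained in the block.

If they involve three arcs, we say that they are \emph{linked}. They then have representatives whose union is a subtree $Y$ with three edges and four vertices. The block consists of the $16$ trees obtained by equivariantly replacing $Y$ by a tree on the same four vertices. The lines contained in this block are given by the slides performed among these four vertices.

\begin{lemma}\label{blocks}
The set of trees $T'\in\cR$ such that $\Gamma_T(\{\sigma,\tau\})\preceq\Gamma_{T'}$ is equal to $\cB(\sigma,\tau)$ if $\sigma$ and $\tau$ involve three or four arcs. It is infinite if they involve two arcs.
\end{lemma}

\begin{proof}
Assume that $\sigma$ and $\tau$ are linked. By Lemma \ref{closure}, the turns with finite orbit are the turns of $Y$. Distinct translates of $Y$ have no common edge. So $T'$ belongs to our set if and only if each of its edges is either an edge of $T$, or joins two vertices of a translate of $Y$. Since $T'$ is a tree, this means that $T'\in\cB(\sigma,\tau)$. The case of four arcs is the same, with two subtrees of two edges in place of $Y$.

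Assume now that only two arcs are involved. There are three cases. If $\sigma=(d,d')$ and $\tau=(d,gd')$, then $\Gamma_T(\{\sigma,\tau\})$ fixes all turns $(d,g^nd')$, so our set contains all trees $T[d,g^nd']$. If $\sigma$ and $\tau$ have exactly one end in common, then their other ends are the two ends of a loop. By Lemma \ref{closure} the turn between the reference directions of these two ends is fixed, so we may slide the common end around the loop any number of times. Finally, if they have no end in common, there is a bi-infinite path $\dots,x_0,y_0,x_1,y_1,\dots$ that alternately crosses $\sigma$ and $\tau$. For every $n$, we may replace the two arcs by the orbits of $[x_n,y_0]$ and $[x_{n+1},y_0]$.
\end{proof}

\begin{de}
A bijection $\phi:\cR(G)\to\cR(G')$ is \emph{block-preserving} if the following hold for both $\phi$ and $\phi^{-1}$.
\begin{itemize}
\item Lines are sent to lines. Hence $\phi$ induces a bijection from the proper turns of $T$ to those of $\phi(T)$.
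\item If two proper turns $\sigma,\tau$ of a tree involve three (resp.\ four) arcs, then so do $\phi(\sigma),\phi(\tau)$, and $\phi(\cB(\sigma,\tau))=\cB(\phi(\sigma),\phi(\tau))$.
\end{itemize}
\end{de}

This notion does not refer to $\Gamma$, and isomorphisms $G\to G'$ induce block-preserving bijections. Corollary \ref{lines} and Lemma \ref{blocks} have the following immediate consequence.

\begin{prop}\label{block-preserving}
Let $\phi:\cR(G)\to\cR(G')$ be a bijection. Assume that for all $T_0,\dots,T_p\in\cR(G)$, we have $\Gamma_{T_1}\cap\dots\cap\Gamma_{T_p}\preceq\Gamma_{T_0}$ if and only if $\Gamma'_{\phi(T_1)}\cap\dots\cap\Gamma'_{\phi(T_p)}\preceq\Gamma'_{\phi(T_0)}$. Then $\phi$ is block-preserving.\qed
\end{prop}

\section{Quasi-isometries permute the stabilizers of reduced trees}\label{sec-homology}

Choose a finite set $\cR_0$ of representatives of the $\Gamma^0$-orbits in $\cR$. For $T\in\cR$, let
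$$E_T:=\{\gamma\in\Gamma^0\mid\gamma^{-1}T\in\cR_0\}.$$
This is a left coset of the stabilizer of a tree in $\cR_0$. It lies at finite Hausdorff distance from $\Gamma_T$, and $E_{\gamma T}=\gamma E_T$ for all $\gamma\in\Gamma^0$. We use similar notations for $G'$ and $\Gamma'$. This section is devoted to the following statement.

\begin{prop}\label{permute}
Let $f:\Gamma^0\to\Gamma'^0$ be a quasi-isometry. There is a unique bijection $\phi:\cR(G)\to\cR(G')$ such that $f(E_T)$ is at finite Hausdorff distance from $E_{\phi(T)}$ for all $T$. This distance is bounded in terms of the constants of $f$, and $\phi$ is block-preserving.
\end{prop}

\subsection{Controlled endomorphisms}

\begin{lemma}\label{scalar-1}
Let $L$ be a group with a finite free resolution of length $n$ over $\K$, and let $a<n$. Assume that $H^j(L;\K L)=0$ for all $j\le a$. Then every controlled endomorphism $\pi$ of $C^{\ge a}(L)$ that commutes with $\delta$ acts on $H^n(L;\K L)$ as a scalar.
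\end{lemma}

\begin{proof}
Let $b$ be a cell of degree $a-1$, viewed as a cochain. Then $\pi(\delta b)$ is a cocycle supported in a ball of bounded radius around $b$. Cocycles supported in a given ball form a finite-dimensional space, and all balls of a given radius are translates of each other. As $H^a(L;\K L)=0$, we can therefore write $\pi(\delta b)=\delta b'$, with $b'$ supported at bounded distance from $b$. We let $\pi(b):=b'$.

Repeating this in lower degrees extends $\pi$ to a controlled endomorphism of the complex $C^\ast(L)$. By (C2), its transpose is homotopic to a scalar through a controlled homotopy. Transposing this homotopy proves the lemma.
\end{proof}

\begin{lemma}\label{scalar-2}
Let $1\to A\to P\to Q\to 1$ be an exact sequence. Assume that $A=H_1\times\dots\times H_s$ with $s\ge 1$, where the $H_i$ are one-ended groups of type $F$ and of dimension $m$ over $\K$, and that $Q$ is a duality group of type $F$ and dimension $q$. Let $\nu:=sm+q$. Then $H^\nu(P;\K P)\neq 0$, and every controlled endomorphism $\pi$ of $C^{\ge\nu-m+1}(P)$ that commutes with $\delta$ acts on $H^\nu(P;\K P)$ as a scalar.
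\end{lemma}

\begin{proof}
We first untwist the extension. Choose resolutions $F^{H_i}$ and $F^Q$ of lengths $m$ and $q$, let $F^A$ be the tensor product of the $F^{H_i}$, and let $F^P$ be the resolution used for $P$. Both $F^P$ and $F^A\otimes F^Q$ are free resolutions of $\K$ over $\K A$, where $A$ acts trivially on $F^Q$. In both of them the cells lie over points of $Q$, with finitely many $A$-orbits over each point, and the boundary map has bounded displacement in $Q$.

In both of them, a reduced cycle that lies over a ball of $Q$ bounds over a concentric ball, whose radius only depends on the first radius. For $F^A\otimes F^Q$ this follows from the K\"unneth formula. For $F^P$, we may translate the center of the ball to the identity, and then use an $A$-equivariant homotopy equivalence with the finitely generated resolution $F^A$.

The usual inductive construction thus gives $A$-equivariant homotopy inverse chain maps between $F^P$ and $F^A\otimes F^Q$, such that the maps and the homotopies have bounded displacement in $Q$. By equivariance, they are controlled over every bounded subset of $Q$. Their transposes give a homotopy equivalence between $C^\ast(P)$ and
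$$C:=C^\ast(H_1)\otimes\dots\otimes C^\ast(H_s)\otimes C^\ast(Q).$$
In particular, $H^\nu(P;\K P)$ is the tensor product of the top cohomology groups of the factors, and it is nonzero. We transport $\pi$ to an endomorphism $\widetilde\pi$ of $C^{\ge\nu-m+1}$ that commutes with $\delta$. It has bounded displacement in $Q$, and it is controlled over every bounded subset of $Q$.

For each $L\in\{H_1,\dots,H_s,Q\}$, let $n_L$ be the dimension of $L$. Let $u_L$ be a cochain of degree $n_L$, and let $z_L$ be a linear form on $H^{n_L}(L;\K L)$. We view $z_L$ as a linear form on $C^\ast(L)$ that vanishes in lower degrees. Let
$$\beta:=\Big\langle\bigotimes_L z_L,\ \widetilde\pi\Big(\bigotimes_L u_L\Big)\Big\rangle.$$
Fix one factor $L$. Tensoring with the $u_{L'}$ for $L'\neq L$ maps $C^\ast(L)$ to $C$, and evaluating the $z_{L'}$ for $L'\neq L$ maps $C$ to $C^\ast(L)$. Up to a shift and signs, both are chain maps. Composing them with $\widetilde\pi$ gives an endomorphism of $C^{\ge n_L-m+1}(L)$ that commutes with $\delta$.

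This endomorphism is controlled. If $L=Q$, this is because $\widetilde\pi$ has bounded displacement in $Q$. If $L=H_i$, it is because everything takes place over a bounded neighborhood of the support of $u_Q$. So Lemma \ref{scalar-1} applies. For $L=H_i$ we take $a=1$ and use one-endedness. For $L=Q$ we take $a=q-1$ and use duality, together with the inequality $m\ge 2$.

We conclude that for each $L$, the number $\beta$ is the product of $\langle z_L,u_L\rangle$ with a quantity that does not depend on $(u_L,z_L)$. Changing one factor at a time, we get $\beta=\lambda\prod_L\langle z_L,u_L\rangle$ for a constant $\lambda$. Hence $\widetilde\pi$ acts by $\lambda$ in degree $\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{permute}}

\paragraph{A splitting in high degrees.}
Let $\nu:=2rm+q$. A $p$-simplex of the spine is a chain $T_0<\dots<T_p$, and its stabilizer in $\Gamma^0$ is $\Gamma_{T_p}$. Every collapse in the chain decreases the number of orbits of nonspecial vertices, so $p\le n(T_p)$. By \eqref{euler}, we get
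$$p+ms(T_p)+q\le\nu-(m-1)\,n(T_p).$$
The right-hand side is at most $\nu-m+1$, unless the simplex is a single reduced tree.

Apply Wall's construction to the chain complex of the spine, resolving each stabilizer as in Section \ref{sec-coarse}. We get a finite free resolution $F$ of length $\nu$ for $\Gamma^0$. It contains a family of subcomplexes $F^T$, indexed by $T\in\cR$, no two of which share a cell. Each $F^T$ is a translate of the resolution of the stabilizer of a tree in $\cR_0$, and its cells are located in $E_T$. Moreover, \emph{every cell of degree at least $\nu-m+2$ belongs to some $F^T$}.

Let $C^\ast(T)$ be the complex of finitely supported cochains on $F^T$, and let $D_T$ be its cohomology in degree $\nu$. Let $\rho_T:C^\ast(\Gamma^0)\to C^\ast(T)$ be the restriction, and let $j_T$ be the extension by zero. The map $\rho_T$ commutes with $\delta$. By the property above, $j_T$ commutes with $\delta$ on cochains of degree at least $\nu-m+1$, and $\sum_Tj_T\rho_T$ is the identity in degree $\nu$. Hence
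$$H^\nu(\Gamma^0;\K\Gamma^0)=\bigoplus_{T\in\cR}D_T,$$
and every summand is nonzero by Lemma \ref{scalar-2}. By (C1) and (C2), the top degree of this cohomology is a quasi-isometry invariant. So the integer $\nu$ is the same for $\Gamma$ and $\Gamma'$.

\paragraph{Definition of $\phi$.}
Let $g$ be a quasi-inverse of $f$, and fix $T\in\cR(G)$. For $T'\in\cR(G')$, let
$$\pi_{T'}:=\rho_T\circ f^\#\circ j_{T'}\circ\rho_{T'}\circ g^\#\circ j_T.$$
This is a controlled endomorphism of $C^{\ge\nu-m+1}(T)$ that commutes with $\delta$. By \eqref{stab} and Lemma \ref{scalar-2}, it acts on $D_T$ as a scalar. A given cochain is killed by all but finitely many $\pi_{T'}$. Since $f^\#g^\#$ is the identity in cohomology, the sum of the $\pi_{T'}$ is the identity on $D_T$. So we can choose $T'$ such that $\pi_{T'}$ acts on $D_T$ as a nonzero scalar. We let $\phi(T):=T'$.

Some cell $b$ of $F^T$ of degree $\nu$ has nonzero class in $D_T$. So do all its translates under $\Gamma_T$, and there is one located at each point of $E_T$. For each such translate $\gamma b$ we have $\pi_{T'}(\gamma b)\neq 0$, so the support of $g^\#(\gamma b)$ contains a cell of $F^{T'}$. This shows that $f(E_T)$ lies in a neighborhood of $E_{\phi(T)}$, whose radius only depends on the constants of $f$.

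\paragraph{End of the proof.}
Exchanging $f$ and $g$ gives a map $\phi':\cR(G')\to\cR(G)$. The set $E_T$ lies in a bounded neighborhood of $E_{\phi'\phi(T)}$, so $\phi'\phi(T)=T$ by Corollary \ref{lines}. Likewise $\phi\phi'$ is the identity. Hence $\phi$ is a bijection, and the Hausdorff distance between $f(E_T)$ and $E_{\phi(T)}$ is uniformly bounded. Uniqueness of $\phi$ also follows from Corollary \ref{lines}. By the facts recalled in Section \ref{sec-coarse}, the relations appearing in Proposition \ref{block-preserving} can be read on the bounded neighborhoods of the sets $E_T$. So $\phi$ is block-preserving.\qed

\section{Rigidity of block-preserving bijections}\label{sec-comb}

A reduced tree $T$ is a \emph{star} if $T/G$ has a vertex, its \emph{center}, such that all other vertices have valence $1$ and are adjacent to it. These other vertices are the \emph{leaves}. Every arc of a star is either a loop at the center or a \emph{leg}, joining the center to a leaf. A \emph{$G_1$-star} is a star whose center is the orbit of $G_1$.

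\begin{prop}\label{comb}
Let $\phi:\cR(G)\to\cR(G')$ be a block-preserving bijection. Then there is an isomorphism $\theta:G\to G'$ such that $\phi(T)=\theta T$ for every $G_1$-star $T$.
\end{prop}

Since $\phi$ sends neighbors to neighbors and lines to lines, it sends the oriented proper turns of $T$ to those of $\phi(T)$, in a way compatible with reversing orientations.

\subsection{Recovering the factors}

\begin{lemma}\label{four}
A line-preserving bijection between two blocks of $16$ trees is induced by a bijection between their sets of four vertices.
\end{lemma}

\begin{proof}
Among the trees on four vertices, there are $4$ tripods and $12$ paths. A tripod lies on three lines of the block, and a path lies on two. So tripods go to tripods, and this defines a bijection between the sets of vertices. It remains to see that a line-preserving permutation of a block that fixes the tripods is trivial.

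A path is a neighbor of exactly two tripods, namely those centered at its inner vertices. So the pair of inner vertices of a path is preserved. The line through the tripod centered at $c$ given by the turn $([c,a],[c,b])$ contains two paths, with inner vertices $\{c,a\}$ and $\{c,b\}$. Hence this line is preserved, and both of its paths are fixed. Every path lies on such a line.
\end{proof}

In particular, let $d_1,d_2,d_3$ be directions of $T$ with the same origin, lying in three distinct arcs. Then there are directions $e_1,e_2,e_3$ of $\phi(T)$ with the same origin, lying in three distinct arcs, such that
\begin{equation}\label{triangle}
\phi(d_i,d_j)=(e_i,e_j)\quad\text{for all }i\neq j.
\end{equation}

\begin{lemma}\label{local}
Let $x$ be a vertex of $T\in\cR(G)$ that is incident to at least three arcs. Then there are a vertex $x'$ of $\phi(T)$, an isomorphism $\alpha:G_x\to G'_{x'}$ between the stabilizers, and an $\alpha$-equivariant bijection $\Phi$ from the directions at $x$ to the directions at $x'$, such that $\phi(d,d')=(\Phi d,\Phi d')$ whenever $d$ and $d'$ lie in distinct arcs.
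\end{lemma}

\begin{proof}
All directions of $T$ in this proof have origin $x$. We first observe that the first end of the oriented turn $\phi(d,d')$ only depends on $d$. Indeed, if $d'$ and $d''$ lie in distinct arcs, then \eqref{triangle} compares $\phi(d,d')$ with $\phi(d,d'')$. If they lie in the same arc, we compare both with a direction in a third arc.

Fix $d_0$, and choose a direction $e_0$ representing the first end of the turns $\phi(d_0,\cdot)$. Let $x'$ be its origin. For $d$ outside the arc of $d_0$, define $\Phi d$ by $\phi(d_0,d)=(e_0,\Phi d)$. By \eqref{triangle}, the desired formula holds for proper pairs that avoid the arc of $d_0$.

For $d$ in the arc of $d_0$, choose $d_1$ outside this arc. By our observation, there is a unique direction $\Phi d$ such that $\phi(d_1,d)=(\Phi d_1,\Phi d)$. By \eqref{triangle}, it does not change if we replace $d_1$ by a direction in another arc. There are at least two arcs to choose from, so it does not depend on $d_1$ at all. The formula now holds for all proper pairs.

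Let $g\in G_x$. The pairs $(d,d')$ and $(gd,gd')$ define the same oriented turn. So there is $\alpha(g)\in G'_{x'}$ such that $\Phi(gd)=\alpha(g)\Phi d$ and $\Phi(gd')=\alpha(g)\Phi d'$. Stabilizers of directions are trivial, and any two directions are joined by a chain of proper pairs. Hence $\alpha(g)$ does not depend on the pair, and $\alpha$ is a homomorphism.

Finally, we apply the same construction to $\phi^{-1}$ at $x'$. Composing the resulting map with $\Phi$, in either order, gives a map that preserves all oriented proper turns at a vertex. Such a map is the action of a group element. So $\Phi$ and $\alpha$ are bijective.
\end{proof}

Let $\psi$ be a block-preserving permutation of $\cR(G)$, let $T\in\cR(G)$, and let $w$ be a vertex of $T/G$. We say that $\psi$ \emph{freezes} $w$ in $T$ if it fixes $T$ and all proper turns of $T$ at $w$.

Let $T$ be a star, and let $d_j$ be a direction at the center in the leg of a leaf $j$. A \emph{$j$-neighbor} of $T$ is a tree of the form $T[d,d_j]$. A \emph{double $j$-neighbor} is obtained by sliding along $d_j$ two directions $d,d'$ that lie in distinct arcs. It belongs to the block of the turns $(d,d_j)$ and $(d',d_j)$, where it is the tripod centered at the endpoint of $d_j$.

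\begin{lemma}\label{normalize}
Let $T_0$ be a $G_1$-star. There is an isomorphism $\theta:G\to G'$ such that $\psi:=\theta^{-1}\phi$ freezes the center of $T_0$, and freezes each leaf $j$ in some double $j$-neighbor of $T_0$.
\end{lemma}

\begin{proof}
Let $x_1$ be the vertex with stabilizer $G_1$. Lemma \ref{local} gives $x_1'$, $\alpha_1$ and $\Phi$. All proper turns of $T_0$ are at the center, so all proper turns of $\phi(T_0)$ are at the orbit of $x_1'$. Hence $\phi(T_0)$ is a star with this center. The map $\Phi$ induces a bijection between the ends at the two centers. It preserves the pairs of ends that do not form proper turns, so it matches loops with loops and legs with legs.

Choose reference directions $d_h$ at $x_1$. For the leg of a leaf $j$, let $x_j$ be the endpoint of the reference direction. We may assume that its stabilizer is $G_j$. For each loop, let $t_l\in G$ be the element sending one reference direction to the reverse of the other. Then
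$$G=G_1\ast\dots\ast G_k\ast\langle t_1,\dots,t_N\rangle.$$
The directions $\Phi d_h$ define in the same way vertices $x_j'$ and a decomposition of $G'$, with factors $G_j'$ and stable letters $t_l'$.

For each leaf $j$, let $T^j$ be a double $j$-neighbor of $T_0$ defined by reference directions. By Lemma \ref{four}, the tree $\phi(T^j)$ is the corresponding double neighbor of $\phi(T_0)$, and $\phi$ matches the turns between the three edges of the tripod at $x_j$ with those at $x_j'$. Apply Lemma \ref{local} to $T^j$ at $x_j$. After composing with the action of an element of $G'$, we get an isomorphism $\alpha_j:G_j\to G_j'$, and an $\alpha_j$-equivariant map $\Phi_j$ which sends these three edges to the corresponding ones.

Let $\theta$ be equal to $\alpha_j$ on $G_j$ for all $j\in\{1,\dots,k\}$, and send $t_l$ to $t_l'$. Then $\theta T_0=\phi(T_0)$ and $\theta T^j=\phi(T^j)$. Moreover, $\theta$ agrees with $\Phi$ and with $\Phi_j$ on one direction in each end. By equivariance, it agrees with them on all directions at $x_1$ and at $x_j$.
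\end{proof}

\subsection{Propagation}

Let $\psi$ be a block-preserving permutation of $\cR(G)$.

\begin{lemma}\label{fix-block}
If $\psi$ fixes $T$ and two linked turns $\sigma,\tau$ of $T$, then it fixes every tree in $\cB(\sigma,\tau)$.
\end{lemma}

\begin{proof}
By Lemma \ref{four}, $\psi$ acts on the block through a permutation of four vertices. This permutation preserves a tripod or a path, together with two of its turns. So it is trivial.
\end{proof}

\begin{lemma}\label{transport}
Let $T$ and $T_1$ be neighbors, both fixed by $\psi$. Let $w$ be an orbit of vertices that is incident to an arc not involved in the slide. If $\psi$ freezes $w$ in $T$, then it freezes $w$ in $T_1$.
\end{lemma}

\begin{proof}
Let $\tau$ be the turn of $T$ defining the line through $T$ and $T_1$. It is fixed by $\psi$. Let $\Delta$ be a triangle in which the slide takes place, and call \emph{outer} the arcs not involved in the slide. Let $\sigma_1=(d,d')$ be a proper turn of $T_1$ at $w$.

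Assume that $d$ and $d'$ are both outer. Then they also form a turn $\sigma$ of $T$, which is fixed by $\psi$. So $\psi$ preserves $\cB(\sigma,\tau)$. The line of $\sigma_1$ is the only line of this block through $T_1$ that does not contain $T$. Hence $\sigma_1$ is fixed.

Assume that $d$ is outer and $d'$ is a side of $\Delta$. The origin of $d$ is also incident to a side of $\Delta$ that belongs to $T$, and this side forms with $d$ a turn $\sigma$ of $T$ at $w$. The turns $\sigma$ and $\tau$ are linked, and their block contains the line of $\sigma_1$. So $\sigma_1$ is fixed by Lemma \ref{fix-block}.

Finally, if neither $d$ nor $d'$ is outer, choose an outer direction $d''$ with the same origin. The turns $(d'',d)$ and $(d'',d')$ of $T_1$ are fixed by the previous case. They are linked, and their block contains the line of $\sigma_1$. Lemma \ref{fix-block} applies again.
\end{proof}

Let $T$ be a $G_1$-star whose center is frozen. By Lemma \ref{fix-block}, all neighbors of $T$ and all its double $j$-neighbors are fixed. By Lemma \ref{transport}, the center is frozen in every neighbor of $T$. Say that a leaf $j$ is \emph{steady} in $T$ if it is frozen in some $j$-neighbor of $T$.

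A steady leaf is then frozen in all $j$-neighbors. Indeed, if $d$ and $d'$ lie in distinct arcs, then $T[d,d_j]$ and $T[d',d_j]$ have a double $j$-neighbor of $T$ as a common neighbor, and we apply Lemma \ref{transport} twice. If they lie in the same arc, we pass through a third arc. The same lemma shows that $j$ is steady whenever it is frozen in some double $j$-neighbor. We say that $T$ is \emph{steady} if its center is frozen and all its leaves are steady.

There are two kinds of \emph{moves} from a $G_1$-star to another one. In the first, a direction $d$ at the center slides along a loop. In the second, it slides along the leg of a leaf $j$, and then slides back along another edge of this leg. In both cases, we call the arc of $d$ the \emph{moving arc}, and the loop or leg the \emph{guiding arc}. The inverse of a move is a move.

\begin{lemma}\label{moves}
If $T$ is steady, and if $T_1$ is obtained from $T$ by a move, then $T_1$ is steady.
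\end{lemma}

\begin{proof}
\emph{Step 1: the center.} For a move of the first kind, $T_1$ is a neighbor of $T$, so its center is frozen. For a move of the second kind, let $U$ be the intermediate tree. Both the center and $j$ are frozen in $U$. The turn at $j$ leading to $T_1$ is linked to a turn at the center, between the guiding arc and a third arc. So $T_1$ is fixed by Lemma \ref{fix-block}, and its center is frozen by Lemma \ref{transport}. As $U$ is a $j$-neighbor of $T_1$, the leaf $j$ is steady in $T_1$. This step only uses that the center of $T$ is frozen, and that the leaf of the guiding arc, if there is one, is steady.

\emph{Step 2: the leaves of the other stationary legs.} Let $i$ be a leaf whose leg is neither moving nor guiding. Since $r\ge 4$, we can choose a direction $c$ at the center in a fourth arc. Sliding $c$ along the leg of $i$ commutes with the move. So the move takes an $i$-neighbor $V$ of $T$ to an $i$-neighbor $V_1$ of $T_1$, by one or two slides that do not involve the arc of $c$.

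The trees $V$ and $V_1$ are fixed, because the centers of $T$ and $T_1$ are frozen. The intermediate tree, if there is one, is fixed by Lemma \ref{fix-block}: it comes from a slide at the center of $V$, which is frozen and incident to at least three arcs. In all these trees, $i$ is incident to the arc of $c$. By Lemma \ref{transport}, the vertex $i$ is frozen in $V_1$, so $i$ is steady in $T_1$. This step only uses that both centers are frozen and that $i$ is steady in $T$.

\emph{Step 3: the leaf of the moving arc.} Assume that $d=[x,x_i]$ lies in the leg of a leaf $i$, and that the move replaces it by $[z,x_i]$. Choose a direction $c=[x,y]$ in an arc that is neither moving nor guiding. Let $T_2$ be the star obtained from $T_1$ by performing the same move on $c$, which replaces it by $[z,y]$. The center of $T_2$ is frozen, by Step 1 applied to $T_1$.

Let $V:=T[c,d]$, which contains the edges $[x,x_i]$ and $[x_i,y]$. Performing the move on $d$ in $V$ gives a tree $V_2$ containing $[z,x_i]$ and $[x_i,y]$, and $V_2$ is an $i$-neighbor of $T_2$. The center of $V$ is frozen, and it is incident to at least three arcs since $r\ge 4$. The argument of Step 2 therefore shows that $i$ is frozen in $V_2$. So $i$ is steady in $T_2$. The move from $T_2$ back to $T_1$ does not involve the leg of $i$, so $i$ is steady in $T_1$ by Step 2.
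\end{proof}

\begin{proof}[Proof of Proposition \ref{comb}]
Choose $T_0$ and $\theta$ as in Lemma \ref{normalize}, so that $T_0$ is steady for $\psi=\theta^{-1}\phi$. In view of Lemma \ref{moves}, it is enough to check that any two $G_1$-stars are joined by a sequence of moves.

The group $\Out(G,\cF)$ is transitive on $G_1$-stars. By a theorem of Fouxe-Rabinovitch \cite{FR40,Gil87}, it is generated by the following automorphisms:
\begin{itemize}
\item automorphisms of the factors $G_i$, and permutations and inversions of the $t_l$;
\item conjugations of one factor $G_i$ by $a$, and left or right multiplications of one letter $t_l$ by $a$, where $a$ is an element of another factor, another letter, or the inverse of another letter.
\end{itemize}
Up to an inner automorphism, a conjugation of $G_1$ is a product of the other generators, so we may discard it. The generators of the first type fix $T_0$, and so do those with $a\in G_1$. Each remaining generator changes $T_0$ by one move.
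\end{proof}

\section{Quasi-isometric rigidity}\label{sec-end}

\begin{lemma}\label{finite}
There is a finite set $\mathcal{S}$ of $G_1$-stars whose pointwise stabilizer in $\Out(G)$ is finite. The action of $\Out(G)$ on $\cR$ is faithful.
\end{lemma}

\begin{proof}
We keep the notations from the proof of Lemma \ref{normalize}. Let $\mathcal{S}$ consist of $T_0$ and of finitely many stars obtained from it by one move. We choose the moves so that the new edges cross the following turns of $T_0$:
\begin{itemize}
\item all proper turns $(d_h,ad_{h'})$ at $x_1$, where $a$ is trivial or belongs to a given finite generating set of $G_1$;
\item the turns $([x_j,x_1],a[x_j,x_1])$ at each leaf $j$, where $a$ belongs to a given finite generating set of $G_j\smallsetminus\{1\}$.
\end{itemize}
Consider an element of $\Out(G)$ that fixes each tree in $\mathcal{S}$ and each of its ends. It fixes all these oriented turns. Choose a representative automorphism that fixes one reference direction at $x_1$. It then fixes all of them, hence the letters $t_l$, and it fixes the generators of every $G_j$. So it is the identity. This proves the first assertion.

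An element that fixes all reduced trees fixes all oriented proper turns. As every arc has an end in a proper turn, it fixes all ends, so it is trivial by the above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-main}]
After restricting $f$ and changing it by a bounded amount, we may assume that it is a quasi-isometry from $\Gamma^0$ to $\Gamma'^0$. Let $\phi$ be given by Proposition \ref{permute}, and let $\theta$ be given by Proposition \ref{comb}.

Let $\gamma\in\Gamma^0$ and $T\in\mathcal{S}$. The point $\gamma$ is at bounded distance from $E_{\gamma T}=\gamma E_T$, and $\gamma T$ is a $G_1$-star. So $f(\gamma)$ is at bounded distance from $E_{\phi(\gamma T)}=E_{\theta\gamma T}$. In other words, the tree $f(\gamma)^{-1}\theta\gamma T$ belongs to a finite subset of $\cR(G')$, which only depends on the constants of $f$. By Lemma \ref{finite}, only finitely many outer isomorphisms $G\to G'$ send $\mathcal{S}$ into this finite subset. This proves the finiteness statement, with the required uniformity.

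Now let $\theta$ be any outer isomorphism such that $f(\gamma)^{-1}\theta\gamma$ takes finitely many values. For every $A\subseteq\Gamma$, each of the sets $f(A)$ and $\theta A\theta^{-1}$ is contained in finitely many right translates of the other. Taking $A=\Gamma$ shows that $\theta\Gamma\theta^{-1}$ and $\Gamma'$ are commensurable. Taking $A=\Gamma_T$ and using Corollary \ref{lines} shows that $\phi(T)=\theta T$ for all $T\in\cR(G)$. So $\theta$ is unique by Lemma \ref{finite}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-cor}]
Let $\Lambda$ be a finitely generated group, and let $p:\Lambda\to\Gamma$ be a quasi-isometry, with a quasi-inverse $\bar p$ such that $\bar p(1)=1$. The maps $f_\lambda:\gamma\mapsto p(\lambda\bar p(\gamma))$ are quasi-isometries of $\Gamma$ with uniform constants. Let $\theta_\lambda\in\Out(G)$ be the element associated to $f_\lambda$ by Theorem \ref{intro-main}. As $f_\lambda f_\mu$ is at bounded distance from $f_{\lambda\mu}$, uniqueness shows that $\lambda\mapsto\theta_\lambda$ is a homomorphism.

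Evaluating at $\gamma=1$, we get a finite set $\Omega\subseteq\Out(G)$ such that $\theta_\lambda\in p(\lambda)\Omega$ for all $\lambda\in\Lambda$. Since $p$ is finite-to-one, our homomorphism has finite kernel. Since $p$ is coarsely surjective, the image of our homomorphism and $\Gamma$ are each contained in finitely many right translates of the other. So they are commensurable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-hyp}]
Let $H$ be a one-ended torsion-free hyperbolic group. It is of type $F$, and its nontrivial elements have cyclic centralizers, hence infinite conjugacy classes. So $G\in\mathcal{G}_m$.

By \cite{Sel97,Lev05}, a finite-index subgroup of $\Out(H)$ is an extension of a product of mapping class groups of finite-type surfaces by a finitely generated free abelian group. Mapping class groups are virtually duality groups of type $F$ \cite{Har86,Iva87}, and duality groups of type $F$ are stable under extensions \cite{BE73}. So $\Out(H)$ is virtually a duality group of type $F$. The product of the groups $\Out(G_i)$ has finite index in $\Out(G)/\Out^t(G)$, so $\Out(G)$ is admissible. The three assertions now follow from Theorem \ref{intro-main} and Corollary \ref{intro-cor}.
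\end{proof}

\begin{rk}\label{limits}
Our argument relies on the gap of $m-1$ degrees between the stabilizers of reduced trees and the rest of the spine. If the factors are cyclic, then $m=1$ and this gap closes, so that top-dimensional cycles can pass from one stabilizer to another. This is why we get no information on $\Out(F_N)$. If the factors have different dimensions, then some reduced trees do not contribute to the top degree, and these trees are needed in Section \ref{sec-comb}.
\end{rk}

\end{document}
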